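\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KL}{\mathrm{KL}}

\title{On the complexity of planar point location and the (approximate) nearest segment problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the planar point location problem, we store a subdivision of the plane with $n$ edges and coordinates in $\{0,\dots,U-1\}$, and we ask which face contains a query point. Chan and P\v{a}tra\c{s}cu \cite{CP} solve it in linear space with query time $O(\min\{\log n/\log\log n,\sqrt{\log U/\log\log U}\})$. The known lower bounds are those of one-dimensional predecessor search.

We prove in the cell probe model that, for $U\ge n^2$, space $S$ and word size $w$, the query time is
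\[
\Omega\left(\min\left\{\frac{\log n}{\log w},\ \Big(\frac{\log U}{\log w}\Big)^{1/3},\ \Big(\frac{\log U}{\log(2S/n)}\Big)^{1/2}\right\}\right).
\]
It follows that $O(\log n/\log\log n)$ is the best possible bound in terms of $n$, even with polynomial space. For $U=n^{O(1)}$ and near-linear space, the lower bound rises from $\Omega(\log\log n)$ to $\Omega((\log n/\log\log n)^{1/3})$.

The same bound holds for exact nearest neighbor search in the plane, and for estimating the distance to the nearest of $n$ segments within a factor $U^{1/30}$. All results allow randomized queries with constant error probability.
\end{abstract}

\section{Introduction}

In the \emph{static} planar point location problem, we are given a subdivision of the plane by $n$ non-crossing segments whose endpoints have coordinates in $\{0,\dots,U-1\}$. We want to preprocess it so that the face containing a query point can be reported quickly. This is the two-dimensional analogue of searching a sorted list. It underlies many geometric data structures, e.g.\ nearest neighbor search by Voronoi diagrams. Linear space and $O(\log n)$ query time are classical \cite{Kir}. Chan and P\v{a}tra\c{s}cu \cite{CP} used the bounded precision of the input to obtain query time $O(\min\{\log n/\log\log n,\sqrt{\log U/\log\log U}\})$.

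One-dimensional search is much faster. In polynomial space, the predecessor problem has complexity $\Theta(\sqrt{\log n/\log\log n})$ in terms of $n$ \cite{BF,SV}, and in linear space it can be solved in $O(\log\log U)$ time \cite{Wil}. Chan \cite{ChanOrth} achieved the latter bound in the plane when all segments are axis-parallel. Whether arbitrary slopes make the problem harder has remained open. To our knowledge, the only cell probe lower bounds for point location are those inherited from predecessor search \cite{BF,SV,PT06,PT07}.

In this article, we show that slopes do make the problem harder. For $w=\log U=\lceil\log^3 n\rceil$, every data structure of polynomial size needs $\Omega(\log n/\log\log n)$ probes. This matches \cite{CP} and settles the complexity in terms of $n$. For $w=\Theta(\log n)$ and $n^2\le U\le n^{O(1)}$, every data structure of size at most $n2^{(\log n)^{1/3}}$ needs $\Omega((\log n/\log\log n)^{1/3})$ probes. This is an exponential improvement, and it rules out query time $(\log\log U)^{O(1)}$ in near-linear space. We do not determine the exact exponent in terms of $\log U$, which now lies between $1/3$ and $1/2$. Table \ref{tab} compares the bounds.

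\begin{table}[ht]
\centering\scriptsize
\begin{tabular}{lllll}
\textbf{Subdivision}&\textbf{Universe}&\textbf{Space}&\textbf{Query Time}&\textbf{Ref}\\\hline
Axis-parallel&any&$O(n)$&$O(\log\log U)$&\cite{ChanOrth}\\\hline
General&any&$O(n)$&$O(\log n/\log\log n)$&\cite{CP}\\
&worst case&$n^{O(1)}$&$\Omega(\sqrt{\log n/\log\log n})$&\cite{BF,SV}\\
&$\log U=\lceil\log^3 n\rceil$&$n^{O(1)}$&$\Omega(\log n/\log\log n)$&\textbf{New}\\\hline
General&$U=n^2$&$O(n)$&$O((\log n/\log\log n)^{1/2})$&\cite{CP}\\
&$U=n^2$&$n\log^{O(1)}n$&$\Omega(\log\log n)$&\cite{PT06,PT07}\\
&$U=n^2$&$n\log^{O(1)}n$&$\Omega((\log n/\log\log n)^{1/3})$&\textbf{New}
\end{tabular}
\caption{Upper and lower bounds for static planar point location with word size $w=\Theta(\log U)$.}\label{tab}
\end{table}

Our construction resembles the one in Probst's lower bound for Color Distance Oracles \cite{Pro}. He cuts a path into nested intervals of geometrically growing weight and makes two observations. Since the scales are far apart, a crude distance estimate reveals the level at which the query meets the data. Once that level is known, a constant number of hash table look-ups finish the search. The whole difficulty therefore lies in finding the level, and approximation does not remove it.

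On a line, one look-up tests any given level, so the level can be found by binary search. We also use a hierarchy and separated scales, but we have strips in place of intervals and give every strip a random slope. The key for a look-up now depends on the slopes of the enclosing strips, which the query algorithm does not know. We prove that it has to learn them one level at a time.

Probst concludes by a reduction from predecessor search, which is too easy a problem for our purpose. We use round elimination instead \cite{MNSW,SV}, a method that grew out of Ajtai's lower bound \cite{Ajt}. The usual elimination of a message of the query algorithm divides the key length by a large factor, so it can be repeated only $O(\log\log U)$ times. We never eliminate these messages. We postpone them, somewhat as in the message switching of Chakrabarti and Regev \cite{CR}, and show that all of them together fail to reveal the next strip. Each round then costs only an additive amount of precision.

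Finally, we turn to distance queries. As in \cite{Pro}, the separation of scales makes the lower bound immune to approximation: it holds for estimating the distance to the nearest segment within a factor $U^{1/30}$. It also holds for finding the exact nearest of $n$ points, where the bounds of \cite{CP} apply and ours is again tight in terms of $n$. By contrast, approximate nearest \emph{point} queries in the plane reduce to predecessor search \cite{ChanRAM}.

\section{Preliminaries}

We write $[m]=\{0,\dots,m-1\}$, and all logarithms are to base 2. We denote total variation distance by $\TV$, relative entropy by $\KL$, entropy by $\mathbf H$ and mutual information by $\mathbf I$. Pinsker's inequality gives $\TV\le\sqrt{\KL}$.

\textbf{Cell Probe Model.} A data structure occupies $S\ge n$ cells of $w\ge\log S$ bits. A query adaptively reads at most $t$ cells, where $t\ge1$, and computation is free. Preprocessing and queries may share a random string. Each query must be answered correctly with probability at least $2/3$.

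\textbf{Slab Problem.} We are given at most $n$ disjoint segments that all begin on one vertical line and end on another, with endpoints in $[U]^2$. A query is an integer point between the two lines and on no segment. We ask whether the number of segments below it is odd. After adding the two vertical sides and numbering the faces from bottom to top, this is a special case of point location with $O(n)$ edges.

\textbf{Protocols.} An $(r;a_1,a,b)$-protocol has $r$ rounds. In each round, Alice sends a message and Bob replies with $b$ bits. Her first message has $a_1$ bits and her later ones have $a$ bits. At the end, Alice outputs a bit. The players may use public and private coins. We always work with a fixed input distribution, so the coins can be fixed without lowering the success probability.

\textbf{Rejection Sampling.} Let $P,Q$ be distributions on a finite set with $\kappa=\KL(P\|Q)<\infty$, and let $X_1,X_2,\dots$ be independent samples from $Q$. Harsha, Jain, McAllester and Radhakrishnan \cite{HJMR} show how to select an index $J$ such that $X_J$ has distribution $P$ and $J$ has a prefix-free encoding of expected length at most $\kappa+2\log(\kappa+1)+O(1)$.

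\section{A hierarchy of sheared strips}

Fix positive integers $K$, $D$ and $\rho$. Here $K$ is the branching factor, $D$ will bound the total length of Alice's messages, and $\rho$ is the approximation factor. We set
\[
N=2^{4D},\qquad W_0=8\rho N^2,\qquad V_j=KW_{j-1},\qquad W_j=(2N^2+1)V_j\quad(j\ge1).
\]
Let $\mathcal L_j$ be the set of lines $\ell(x)=\alpha x+\beta$ with $\alpha\in[NV_j]$ and $\beta\in[N^2V_j]$.

\begin{definition}
A \emph{hierarchy} of depth $0$ is a single leaf that holds a bit. Its \emph{base line} is $L(x)=0$. A hierarchy of depth $j\ge1$ is a tuple $T=(\ell,T_0,\dots,T_{K-1})$, where $\ell\in\mathcal L_j$ and each $T_k$ is a hierarchy of depth $j-1$. The leaves of $T$ are those of $T_0,\dots,T_{K-1}$, in this order. A leaf with base line $L'$ in $T_k$ has base line
\[
L(x)=\ell(x)+kW_{j-1}+L'(x)
\]
in $T$. In a \emph{random} hierarchy, all lines and bits are uniform and independent.
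\end{definition}

Thus $\ell$ is the lower edge of a strip of height $V_j$, and the strip is cut into $K$ parallel lanes with one smaller hierarchy in each.

\begin{lemma}\label{lem:geo}
In a hierarchy of depth $j$, every base line has non-negative integer coefficients. For all real $x\in[0,N]$, every base line satisfies $0\le L(x)\le W_j-W_0$, and each base line lies at least $W_0$ above the preceding one.
\end{lemma}
\begin{proof}
We use induction on $j$. The term $kW_{j-1}+L'(x)$ lies between $kW_{j-1}$ and $(k+1)W_{j-1}-W_0$. This gives the spacing between different lanes, and the spacing within a lane is inherited. The range follows from $0\le\ell(x)\le2N^2V_j$.
\end{proof}

We define a game $\Gamma_j$ as follows. Draw a random hierarchy $T$ of depth $j$. Independently and uniformly, draw one of its leaves, a coordinate $x\in[N]$ and a noise term $\nu\in[N^2]$. Bob receives $T$. Alice receives the point $(x,L(x)+\nu)$, where $L$ is the base line of the leaf. They win if Alice outputs the bit of that leaf. By Lemma \ref{lem:geo}, their two inputs determine the leaf.

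The next lemma says that a short message about a random point of a strip does not tell its lane, even to someone who knows the strip. The proof is a second moment argument in the style of the leftover hash lemma \cite{ILL}. The noise is essential, since without it Alice could send her coordinates modulo a small prime.

\begin{lemma}\label{lem:hide}
Let $j\ge1$, and let $M$ be a function on $[N]\times\mathbb Z$ that takes at most $2^D$ values. For $\ell\in\mathcal L_j$ and $\lambda:[N]\to\{0,\dots,V_j\}$, let $P_{\ell,\lambda}$ be the distribution of $M(x,\ell(x)+\lambda(x)+\nu)$ for uniform $x\in[N]$ and $\nu\in[N^2]$. Then, for every fixed $\lambda$ and uniform $\ell\in\mathcal L_j$,
\[
\E_\ell\,\TV(P_{\ell,\lambda},P_{\ell,0})\le2^{1-D}.
\]
\end{lemma}
\begin{proof}
Fix a value $m$ of $M$, and let $f(x,z)$ be the indicator of $M(x,z)=m$. Put $\varphi(x,z)=f(x,z+\lambda(x))-f(x,z)$. Take an independent copy $(x',\nu')$ of $(x,\nu)$, and let $Z=\ell(x)+\nu$ and $Z'=\ell(x')+\nu'$. Then
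\begin{equation}\label{eq:square}
\E_\ell\big(P_{\ell,\lambda}(m)-P_{\ell,0}(m)\big)^2=\E\big[\varphi(x,Z)\,\varphi(x',Z')\big].
\end{equation}
The case $x=x'$ contributes at most $1/N$.

Now fix $x\ne x'$, and write $\lambda(x)=c(x-x')+e$ with integers $|c|\le V_j$ and $0\le e<N$. The translation
\[
(\alpha,\beta,\nu)\mapsto(\alpha+c,\ \beta-cx',\ \nu+e)
\]
adds $\lambda(x)$ to $Z$ and leaves $Z'$ unchanged. The triple $(\alpha,\beta,\nu)$ is uniform in a box, so the translation changes its distribution by at most
\[
\frac{|c|}{NV_j}+\frac{|c|x'}{N^2V_j}+\frac{e}{N^2}\le\frac3N
\]
in total variation. Hence the distributions of $(Z+\lambda(x),Z')$ and $(Z,Z')$ are within $3/N$ of each other. The function $(z,z')\mapsto f(x,z)\varphi(x',z')$ has values in $[-1,1]$, so its expectations under these two distributions differ by at most $6/N$. That difference is $\E[\varphi(x,Z)\varphi(x',Z')]$ for the fixed $x,x'$.

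Therefore (\ref{eq:square}) is at most $7/N$. We apply Cauchy--Schwarz and sum over $m$, which bounds the expected distance by $\frac12\,2^D\sqrt{7/N}\le2^{1-D}$.
\end{proof}

\section{Lower bound for the communication game}

In this section we show that the players descend only one level per round, as in pointer chasing \cite{NW}. Bob's first reply is short and he does not know Alice's lane, so the reply says almost nothing about that lane. Alice can therefore make up the reply herself and send her first two messages together.

\begin{lemma}\label{lem:elim}
Let $j,r\ge1$ and $a_1\le D$. If an $(r;a_1,a,b)$-protocol wins $\Gamma_j$ with probability $\sigma$, then an $(r-1;a_1+a,a,b)$-protocol wins $\Gamma_{j-1}$ with probability at least $\sigma-2^{1-D}-\sqrt{b/K}$.
\end{lemma}
\begin{proof}
We may assume that the given protocol is deterministic. Let $M(x,y)$ be Alice's first message, extended arbitrarily to all of $[N]\times\mathbb Z$. Let $R(m,T)$ be Bob's reply to the message $m$.

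An input of $\Gamma_j$ can be generated as follows. Draw $\ell\in\mathcal L_j$ and $k\in[K]$ uniformly. Draw an input $((x,y'),T')$ of $\Gamma_{j-1}$, and set $T_k=T'$. Draw the other $K-1$ hierarchies independently. Finally, put $y=\ell(x)+kW_{j-1}+y'$.

For fixed $\ell$ and $m$, let $Q_{\ell,m}$ be the distribution of $R(m,(\ell,T_0,\dots,T_{K-1}))$ when $T_0,\dots,T_{K-1}$ are independent random hierarchies. Let $Q_{\ell,m}^{k,T'}$ be this distribution conditioned on $T_k=T'$, and put
\[
\Delta(\ell,m,k,T')=\TV\big(Q_{\ell,m}^{k,T'},Q_{\ell,m}\big).
\]
Since the $T_k$ are independent, $\sum_k\mathbf I(R;T_k)\le\mathbf H(R)\le b$. By the inequalities of Pinsker and Jensen, for every fixed $\ell$ and $m$,
\begin{equation}\label{eq:pinsker}
\E_{k,T'}\,\Delta(\ell,m,k,T')\le\sqrt{b/K}.
\end{equation}

We now describe the new protocol on input $((x,y'),T')$. The public coins select $\ell$ and $k$, and a sample $R_m$ from $Q_{\ell,m}$ for every possible message $m$. Alice computes $y$ and $m=M(x,y)$, and she pretends that Bob has replied $R_m$. If $r=1$, she gives her output at once. Otherwise she sends $m$ together with her second message. Bob sets $T_k=T'$ and privately draws the other $K-1$ hierarchies conditioned on $R(m,T)=R_m$, or arbitrarily if this is impossible. Both players then continue the old protocol.

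Had $R_m$ been drawn from $Q_{\ell,m}^{k,T'}$, the other hierarchies would be random and independent of $(\ell,k,x,y',T')$. The execution would then be distributed exactly as in $\Gamma_j$. So the winning probability drops by at most
\[
\delta=\E\,\Delta(\ell,M(x,y),k,T').
\]

We cannot apply (\ref{eq:pinsker}) directly, because $M(x,y)$ is correlated with $k$ and $T'$. Condition on $k$, on $T'$ and on the chosen leaf of $T'$, and let $L'$ be the base line of that leaf. This fixes $\lambda(x)=kW_{j-1}+L'(x)$, which has values in $\{0,\dots,V_j\}$ by Lemma \ref{lem:geo}. The line $\ell$ is still uniform, and given $\ell$ the message has distribution $P_{\ell,\lambda}$. As $0\le\Delta\le1$, Lemma \ref{lem:hide} lets us replace this distribution by $P_{\ell,0}$ at a cost of $2^{1-D}$. After the replacement, the pair $(\ell,m)$ is independent of $(k,T')$. Now (\ref{eq:pinsker}) applies and gives $\delta\le2^{1-D}+\sqrt{b/K}$.
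\end{proof}

\begin{lemma}\label{lem:game}
Let $t\ge1$, $a\ge6$, $D=ta$ and $K=400bt^2$. No $(t;a,a,b)$-protocol wins $\Gamma_t$ with probability more than $0.6$.
\end{lemma}
\begin{proof}
We apply Lemma \ref{lem:elim} $t$ times. Before these applications, the first message has length $a,2a,\dots,ta$ respectively, so it never exceeds $D$. The total loss is at most $2t2^{-6t}+t\sqrt{b/K}\le1/32+1/20<0.1$. We are left with a protocol for $\Gamma_0$ without communication. In $\Gamma_0$, Alice's point is independent of the bit, so this protocol wins with probability exactly $1/2$.
\end{proof}

\section{Lower bound for static point location}

We can now state our main result.

\begin{theorem}\label{thm:main}
Let $U\ge n^2$. Any data structure for the slab problem, and hence for planar point location, that uses $S$ cells of $w$ bits has query time $\Omega(\tau)$, where
\[
\tau=\min\left\{\frac{\log n}{\log w},\ \Big(\frac{\log U}{\log w}\Big)^{1/3},\ \Big(\frac{\log U}{\log(2S/n)}\Big)^{1/2}\right\}.
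\]
This also holds for randomized queries with error probability $1/3$.
\end{theorem}

Before the proof, we recall how a data structure becomes a protocol. In the standard simulation \cite{MNSW}, Alice sends an address of $\log S$ bits and Bob returns the contents of the cell. This suffices for large universes. It gives nothing when $U=n^{O(1)}$, since a few addresses then describe the whole query.

P\v{a}tra\c{s}cu and Thorup \cite{PT06,PT09} overcame this obstacle for other problems by storing $g$ independent instances, so that an address is worth only about $\log(S/g)$ bits. We need a version of their idea that yields a protocol for a single instance and preserves the number of rounds. We obtain it by combining cell sampling \cite{PTW} with rejection sampling. The proof is in Appendix \ref{app:sum}.

\begin{lemma}\label{lem:sum}
There is an absolute integer constant $c_0$ with the following property. Let $\mu$ be a distribution on finitely many pairs $(q,T)$, and let $F(q,T)$ be a bit. Suppose a data structure stores any $T^1,\dots,T^g$ in $S\ge g$ cells of $w\ge\log S$ bits. Suppose that, given $(i,q)$ with $(q,T^i)$ in the support of $\mu$, it returns $F(q,T^i)$ with probability at least $2/3$ using $t$ probes. Then a $(t;a,a,b)$-protocol with
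\[
a=\lceil\log(100tS/g)\rceil\qquad\text{and}\qquad b=c_0tw
\]
computes $F(q,T)$ with probability at least $0.64$ under $\mu$, where Alice holds $q$ and Bob holds $T$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $1\le t\le\epsilon\tau$ for a sufficiently small absolute constant $\epsilon>0$. Then $n$ and $U$ exceed any constant that we need, and $t\le\log n\le w$. We choose, in this order,
\[
b=c_0tw,\quad K=400bt^2,\quad g=\Big\lfloor\frac{n}{4K^t}\Big\rfloor,\quad a=\Big\lceil\log\frac{100tS}{g}\Big\rceil,\quad D=ta,\quad \rho=\lceil U^{1/30}\rceil.
\]
We have $\log K=O(\log w)$. The first term of $\tau$ thus gives $4K^t\le n$, and so $g\ge n/(8K^t)$. It follows that $6\le a=O(\log(2S/n)+t\log w)$.

Let $Y=W_t=8\rho N^2((2N^2+1)K)^t$. The other two terms of $\tau$ give
\[
\log(Y/\rho)=O\big(t(D+\log K)\big)=O\big(t^2\log(2S/n)+t^3\log w\big)=O(\epsilon^2\log U).
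\]
Hence $Y\le U^{1/15}$, and $3gY^6\le3nU^{2/5}\le U$.

Next we draw a hierarchy $T$ of depth $t$. For a leaf with base line $L$, we take the two lines
\[
\begin{array}{lll}
L&\text{and}\quad L+N^2+1&\text{if its bit is }1,\\
L+W_0/2&\text{and}\quad L+W_0/2+1&\text{if its bit is }0.
\end{array}
\]
By Lemma \ref{lem:geo}, these $2K^t$ lines are pairwise disjoint over $[0,N]$ and have values in $[0,Y)$ there. If Alice's input in $\Gamma_t$ is $(x,y)$, we use the point $(x,y+1)$. It lies between $1$ and $N^2$ above the base line of her leaf, and so on none of the lines. Every earlier leaf has both its lines below the point, and every later leaf has both above. Her own leaf has one line below the point if its bit is $1$, and none otherwise. So the number of lines below the point is odd exactly when the bit is $1$.

We stretch the picture horizontally by the factor $Y$. A line $\lambda$ becomes the segment from $(0,\lambda(0))$ to $(YN,\lambda(N))$, and the query becomes $(Yx,y+1)$. All slopes are now in $[0,1]$, and the drawing lies in the box $[Y^6]^2$.

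Given hierarchies $T^1,\dots,T^g$, we translate the drawing of $T^i$ upwards by $3(i-1)Y^6$. This is an instance of the slab problem with at most $n$ segments and coordinates in $[U]$. Each drawing has an even number of segments, so the translated query still reveals the bit of the leaf in $T^i$. By Lemma \ref{lem:sum}, a $(t;a,a,b)$-protocol wins $\Gamma_t$ with probability at least $0.64$. This contradicts Lemma \ref{lem:game}.
\end{proof}

The bounds in the introduction follow by substitution. If $w=\log U\ge\log^3n$ and $S=n^{O(1)}$, then $\tau=\Theta(\log n/\log w)$. If $w$ and $\log U$ are $\Theta(\log n)$ and $S\le n2^{(\log n)^{1/3}}$, then $\tau=\Theta((\log n/\log\log n)^{1/3})$.

\section{Lower bounds for distance queries}

We consider two problems with queries in $[U]^2$. In the \emph{approximate nearest segment problem} with factor $\rho$, we store at most $n$ disjoint segments with endpoints in $[U]^2$. A query asks for a number between $d$ and $\rho d$, where $d$ is its Euclidean distance to the nearest segment. In the \emph{nearest neighbor problem}, we store a list of at most $n$ points of $[U]^2$, and a query asks for the index of a nearest one.

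For the second problem we turn the lines into approximate edges of a Voronoi diagram. The calculation is in Appendix \ref{app:vor}.

\begin{lemma}\label{lem:vor}
Let $Y\ge\max\{N,300\}$ be an integer. Let $\lambda_1,\dots,\lambda_m$ be lines with non-negative integer coefficients and $\lambda_1<\dots<\lambda_m<Y$ on $[0,N]$. There are points $p_1,\dots,p_{2m}\in[Y^6]^2$ and a map $\psi:[N]\times[Y]\to[Y^6]^2$, the map not depending on the lines, with the following property. If $(x,y)$ lies on none of the lines and $p_j$ is a nearest point to $\psi(x,y)$, then exactly $\lfloor j/2\rfloor$ lines pass below $(x,y)$.
\end{lemma}

\begin{theorem}
The lower bound of Theorem \ref{thm:main} holds for the approximate nearest segment problem with factor $U^{1/30}$, and for the nearest neighbor problem.
\end{theorem}
\begin{proof}
We keep the parameters from the proof of Theorem \ref{thm:main}. It suffices to show that one query reveals the bit of Alice's leaf.

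For the nearest segment problem we use the same drawing. If the bit is $1$, a segment passes at most $N^2$ below the query, so the estimate is at most $\rho N^2$. If the bit is $0$, every segment has vertical distance at least $W_0/2-N^2\ge3\rho N^2$ from the query. All slopes are in $[0,1]$, so the Euclidean distance is at least $3\rho N^2/\sqrt2>\rho N^2$. The scale of the estimate therefore determines the bit.

For the nearest neighbor problem we apply Lemma \ref{lem:vor} to the $2K^t$ unstretched lines of each hierarchy, and we translate the boxes as before. This uses $4gK^t\le n$ points. Different boxes are at least $2Y^6$ apart, which exceeds the diameter of a box. So every nearest point lies in the box of the query. Its index gives the number of lines of that hierarchy below $(x,y+1)$, and the parity of this number is the bit.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:sum}}\label{app:sum}

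\begin{proof}
Draw $T^1,\dots,T^g$ independently from the second marginal of $\mu$. Draw $i\in\{1,\dots,g\}$ uniformly, and draw $q$ from $\mu$ conditioned on $T^i$. We fix the coins of the data structure so that it succeeds with probability at least $2/3$ in this experiment. We may assume that it makes exactly $t$ probes. Their addresses $c_1,\dots,c_t$ are then determined by $i$, $q$ and $T^1,\dots,T^g$.

\emph{A protocol with long replies.} The public coins select $i$ and $T^1,\dots,T^{i-1}$. Bob uses his input as $T^i$ and privately draws $T^{i+1},\dots,T^g$. For each round, the public coins also provide an infinite sequence of independent sets of cells. Each set contains every cell independently with probability $p=g/S$.

In round $r$, Alice sends the index of the first set in that round's sequence that contains $c_r$. Call this set $A_r$. Bob replies with the contents $R_r$ of all cells of $A_r$. Alice can thus run the query algorithm, and she succeeds with probability at least $2/3$. The probability that one of her indices exceeds $2^a\ge100t/p$ is at most $te^{-100t}<1/100$.

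\emph{Compressing the replies.} Regard $A_1,\dots,A_r$ as fixed sets. Let $P_r$ be the distribution of the contents of $A_r$ when $T^1,\dots,T^i$ are kept and the other instances are redrawn, conditioned on $A_1,\dots,A_{r-1}$ having contents $R_1,\dots,R_{r-1}$. Define $Q_r$ in the same way, but with $T^i$ redrawn as well. Both players know $Q_r$, and Bob knows $P_r$.

The instances $T^{i+1},\dots,T^g$ are independent of both inputs and of the public coins. They have affected the execution only through the earlier replies. So $P_r$ is the true distribution of $R_r$ given the inputs, the public coins and the earlier messages. Bob therefore need not draw these instances at all. He can produce $R_r$ by rejection sampling from fresh public samples of $Q_r$, and send only the selected index. This does not change the distribution of Alice's output. We claim that
\begin{equation}\label{eq:kl}
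\E\sum_{r=1}^t\KL(P_r\|Q_r)\le3tw.
\end{equation}
Given the claim, Bob sends $O(tw)$ bits in expectation. By Markov's inequality, for a suitable $c_0$ he exceeds $c_0tw$ bits with probability at most $1/100$. We pad short messages and replace overlong ones by arbitrary strings. The success probability remains at least $2/3-2/100>0.64$.

\emph{Proof of the claim.} We evaluate (\ref{eq:kl}) in the protocol with long replies. For a set $A$ of cells and $0\le j\le g$, let $\pi_j(A)$ be the probability that the contents of $A$ stay the same when $T^{j+1},\dots,T^g$ are redrawn. Let $A=A_1\cup\dots\cup A_t$. The products of the conditional probabilities telescope, so the left side of (\ref{eq:kl}) equals
\[
\E\sum_{r=1}^t\log\frac{P_r(R_r)}{Q_r(R_r)}=\E\log\frac{\pi_i(A)}{\pi_{i-1}(A)}.
\]
Given $i$, $q$ and all instances, the sets $A_r$ are independent, and $A_r$ is distributed as a fresh random set with $c_r$ added. We may thus write $A=B\cup\{c_1,\dots,c_t\}$, where $B$ is independent of $(i,q,T^1,\dots,T^g)$ and $\E|B|\le tpS=tg$. Since $\pi_i(A)\le\pi_i(B)$,
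\begin{equation}\label{eq:split}
\log\frac{\pi_i(A)}{\pi_{i-1}(A)}\le\log\frac{\pi_i(B)}{\pi_{i-1}(B)}+\log\frac{\pi_{i-1}(B)}{\pi_{i-1}(A)}.
\end{equation}

The index $i$ is independent of $B$ and of the instances, so the average of the first term over $i$ telescopes. As $\pi_g(B)=1$, its expectation is
\[
\frac1g\,\E\log\frac1{\pi_0(B)}=\frac1g\,\mathbf H(\text{contents of }B\mid B)\le\frac{w\,\E|B|}{g}\le tw.
\]

For the second term, let $X$ consist of $i$, $T^1,\dots,T^{i-1}$, the set $B$ and its contents. Let $Z$ be the list of the $t$ probed addresses with their contents. For a possible value $z$ of $Z$, let $G_z$ be the event that the cells named in $z$ have the contents named in $z$. When $Z=z$, the ratio $\pi_{i-1}(A)/\pi_{i-1}(B)$ equals $\Pr[G_z\mid X]$. The event $Z=z$ implies $G_z$, so this ratio is at least $\Pr[Z=z\mid X]$. The second term of (\ref{eq:split}) therefore has expectation at most $\mathbf H(Z\mid X)\le t(w+\log S)\le2tw$. This proves (\ref{eq:kl}).
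\end{proof}

\section{Proof of Lemma \ref{lem:vor}}\label{app:vor}

\begin{proof}
Put $v_{2i-1}=4\lambda_i(0)-1$ and $v_{2i}=4\lambda_i(0)+1$ for $1\le i\le m$. Then $v_{j+1}-v_j\ge2$ for all $j$, and $v_{2m}-v_1\le4Y$. Define lines $h_1<\dots<h_{2m-1}$ on $[0,N]$ by
\[
h_{2i-1}=4\lambda_i,\qquad h_{2i}=2(\lambda_i+\lambda_{i+1}).
\]
The line $h_j$ has the integer intercept $(v_j+v_{j+1})/2$ and an integer slope $s_j\in[0,4Y]$.

Let $u_1=0$ and $u_{j+1}=u_j-s_j(v_{j+1}-v_j)$. With $\Lambda=16Y^2$ we have $-\Lambda\le u_j\le0$ for all $j$. We set
\[
p_j=(u_j,\Lambda v_j),\qquad\psi(x,y)=(\Lambda^2x,\,4\Lambda y).
\]
After a translation by $(\Lambda,\Lambda)$, all coordinates are non-negative and at most $257Y^5<Y^6$. Expanding the squares gives
\[
\|\psi(x,y)-p_j\|^2-\|\psi(x,y)-p_{j+1}\|^2=2\Lambda^2(v_{j+1}-v_j)\big(4y-h_j(x)\big)+u_j^2-u_{j+1}^2.
\]
Since $|u_j^2-u_{j+1}^2|\le\Lambda^2$, this difference has the sign of the integer $4y-h_j(x)$ whenever that integer is non-zero.

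Suppose that exactly $i$ lines pass below $(x,y)$. Then $h_j(x)<4y$ for $j\le2i-1$, and $h_j(x)>4y$ for $j\ge2i+1$. The distance from $\psi(x,y)$ to $p_j$ thus decreases strictly up to $j=2i$ and increases strictly from $j=2i+1$ on. Every nearest point has index $2i$ or $2i+1$.
\end{proof}

\end{document}
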